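# Continuous inextendibility of big bang singularities without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a continuous extension of a globally hyperbolic spacetime satisfying the timelike convergence condition forces, at every small scale, a timelike geodesic that feels almost no tidal force. This gives obstructions to $C^0$ extensions that need neither symmetry nor a diverging spatial direction. We obtain an open set of Einstein–scalar field data, without symmetry, whose maximal developments are geodesically incomplete and $C^0$-inextendible. We prove $C^0$-inextendibility of the stable Kasner big bangs in the whole subcritical regime, and of the radiation and dust FLRW big bangs. We also prove the $C^0$ formulation of strong cosmic censorship for vacuum $T^3$-Gowdy and Bianchi class A spacetimes, including all Mixmaster solutions.

## 1. Introduction

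Throughout, $(M,g)$ is a smooth, connected, time-oriented, globally hyperbolic spacetime of dimension $d+1$. A *$C^0$ extension* is a smooth isometric embedding of $M$ as a proper open subset of a connected Hausdorff manifold $\widetilde M$ with a continuous Lorentzian metric. No equation, symmetry or causality condition is imposed on $\widetilde M$.

A *past exit curve* is a smooth timelike curve in $\widetilde M$ that starts at a point outside $M$ and is afterwards a future-directed curve in $M$. Future exit curves are defined dually. We call $M$ *past $C^0$-inextendible* if no extension contains a past exit curve. We use two known facts.

- **(F1)** Every $C^0$ extension contains a past or a future exit curve [S1, Lemma 2.17].
- **(F2)** If $M$ is future timelike geodesically complete, there is no future exit curve [GLS].

### Previous results

Sbierski proved that Schwarzschild is $C^0$-inextendible [S1]. His method has been extended to Kasner spacetimes with a negative exponent [Mi], warped-product black holes [Mo, G2], Vaidya spacetimes [MSS] and two-step nilpotent cosmologies, including vacuum Bianchi II [G1]. These spacetimes are highly symmetric, and the proofs need a diverging spatial length or volume. Gunara [G1] names inhomogeneous solutions and the regime of positive Kasner exponents as outside the reach of his method.

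For FLRW, $C^0$-inextendibility was known for classes without particle horizons [S3, Li]. With particle horizons, Lipschitz inextendibility was known [S2]. Other results restrict the extension, or constrain it without excluding it [GL, CK, GB, Le]. Stable big bangs [Sp, FRS], generic Gowdy spacetimes [R4, R5] and Mixmaster spacetimes [R1] were known to be $C^2$-inextendible.

### New results

**Theorem A (no symmetry).**

1. For all smooth Einstein–scalar field data in Speck's open neighbourhood [Sp] of the FLRW data on $S^3$, the maximal globally hyperbolic development is $C^0$-inextendible.
2. The smooth solutions of Fournodavlos–Rodnianski–Speck [FRS] are past $C^0$-inextendible. These are all sufficiently small perturbations of any subcritical Kasner solution, with a scalar field ($d\ge3$) or in vacuum ($d\ge10$).
3. The smooth $3+1$ vacuum Kasner-like solutions of Fournodavlos–Luk [FL] are past $C^0$-inextendible.

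To my knowledge, part 1 gives the first open set of data without symmetry whose developments are incomplete and $C^0$-inextendible.

**Theorem B (FLRW with particle horizons).** Let $g=-dt^2+a(t)^2h$ on $(0,T)\times\Sigma$, where $(\Sigma,h)$ is complete, has constant curvature, and $d\ge2$. Suppose $t\dot a/a\to p$ and $t^2\ddot a/a\to p(p-1)$ as $t\to0$, with $0<p<1$. Then $g$ is past $C^0$-inextendible.

This includes the radiation and dust big bangs, with any spatial curvature and cosmological constant.

**Theorem C (Gowdy).** A vacuum $T^3$-Gowdy spacetime whose asymptotic velocity is nowhere equal to $1$ is $C^0$-inextendible. In particular, this holds for an open and dense set of smooth $T^3$-Gowdy data.

**Theorem D (Bianchi class A).** The maximal development of vacuum Bianchi class A data that are not locally rotationally symmetric (LRS) is $C^0$-inextendible. In types VIII and IX, only the NUT and Taub–NUT solutions are excluded.

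These follow from a general necessary condition for extendibility (Theorem 2.1) and two local criteria (Theorems 3.2 and 4.3). The asymptotics of the solutions are quoted from the literature and stated where they are used. The $C^0$ formulation is not expected to hold in general, because of the Kerr Cauchy horizon [DL].

### Method

Near a boundary point, a continuous metric is almost Minkowskian at every small scale, so timelike volume comparison is almost an equality. The Riccati equation then makes the tidal tensor weakly small along some geodesic. This geodesic may be arbitrarily boosted relative to the cosmological frame, so in a blow-up it may become null. Its limit violates the Hawking–Penrose generic condition.

The idea that almost maximal volume controls the Riccati equation comes from Cheeger–Colding theory [CC]. Maximizers in a boundary chart were used in [GLS], and volume-to-distance ratios in [Le]. Tipler [T] proposed that strong focusing should obstruct continuous extensions; see [O] for limits to that principle.

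We write $\mathrm{Rm}(X,U,U,X)=g(R(X,U)U,X)$, with the sign for which the Jacobi equation is $J''+R(J,\gamma')\gamma'=0$.

## 2. Extensions force almost tidal-free geodesics

Fix a past exit curve $c:(0,s_0]\to M$, parametrized by proper time from its endpoint. It is past-inextendible in $M$. We decrease $s_0$ freely. Put
$$D(a,b)=I^+(c(a))\cap I^-(c(b)),\qquad D=\bigcup_{0<a<s_0}D(a,s_0).$$
We use the following weak form of the timelike convergence condition.

**(R)** For each $\Lambda>1$, $\mathrm{Ric}(v,v)\ge-o(s^{-2})$ as $s\to0$, uniformly over unit timelike vectors $v$ at points of $D(s,\Lambda s)$.

**Theorem 2.1.** Assume (R). For every $\eta\in(0,\frac12]$ and all sufficiently small $s$, there is a future-directed unit-speed timelike geodesic $\gamma:[\eta s,s/\eta]\to M$ such that:

**(a)** $\gamma(\lambda)\in D((1-\eta)\lambda,(1+\eta)\lambda)$ for every $\lambda$;

**(b)** $s\int|\mathrm{Ric}(\gamma',\gamma')|\,d\lambda\le\eta$;

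**(c)** for every parallel field $X\perp\gamma'$ and every $C^1$ function $\varphi$ vanishing at the endpoints,
$$\Big|\int\varphi\,\mathrm{Rm}(X,\gamma',\gamma',X)\,d\lambda\Big|\le\eta\,s^{-1/2}\,\|\varphi'\|_{L^2}\,g(X,X).$$

### The boundary chart

Choose coordinates $(x^0,\vec x)$ centred at the endpoint of $c$, in which $c$ is the positive $x^0$-axis and the metric at the origin is the Minkowski metric $g_0$. Then $c(s)=(s+o(s),0)$.

Let $W=\{2|x^0|+|\vec x|<r_0\}$. Take $r_0$ so small that on $W$ the field $\partial_0$ is timelike and all causal vectors satisfy $|\vec v|\le2|v^0|$. Let $M'$ be the component of $M\cap W$ containing $c$. By connectedness, $\partial_0$ is future directed on $M'$.

**Lemma 2.2.** The spacetime $M'$ is globally hyperbolic. For every $k\in(0,1)$ there is $\delta>0$ with $\{|\vec x|<kx^0,\ x^0<\delta\}\subset M'$.

*Proof.* The time function $x^0$ makes $M'$ strongly causal. For $p,q\in M'$, the set
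$$C_{pq}=\{x:\ |\vec x-\vec p|\le2(x^0-p^0),\ |\vec q-\vec x|\le2(q^0-x^0)\}$$
is a compact subset of $W$. The causal diamond of $p,q$ in $M'$ lies in
$$J_M^+(p)\cap J_M^-(q)\cap C_{pq}\cap M'.$$
This set is compact, since $M$ is globally hyperbolic and $M'$ is closed in $M\cap W$. A strongly causal spacetime with relatively compact diamonds is globally hyperbolic [BEE].

Choose $\delta$ so that the ball of radius $4\delta$ lies in $W$, the axis up to $2\delta$ lies on $c$, and all nonzero vectors with $|\vec v|\le kv^0$ are timelike on that ball. Given $x$ in the stated cone, choose $a\in(0,x^0)$ with $|\vec x|\le k(x^0-a)$. For $\mu\in[0,1]$, the broken line from $(a,0)$ through $(x^0,\mu\vec x)$ to $(2\delta,0)$ is timelike.

The set of $\mu$ for which this line lies in $M'$ is open and contains $0$. It is closed because all such lines lie in one compact diamond of $M'$. Hence it contains $1$. ∎

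Let $s_j\to0$. Put $M_j=M'/s_j$, with metric components $g_j(x)=g(s_jx)$. Then $(M_j,g_j)$ is isometric to $(M',s_j^{-2}g)$, and $g_j\to g_0$ uniformly on bounded sets. Every compact subset of $\{|\vec x|<x^0\}$ lies in $M_j$ for large $j$.

**Lemma 2.3.** Suppose $x_j\to x$ and $y_j\to y$, where $y-x$ is future timelike for $g_0$. Suppose the straight segments $[x_j,y_j]$ lie in $M_j$. Then $x_j\ll y_j$ for large $j$. The maximizing geodesics from $x_j$ to $y_j$ in $M_j$ have lengths tending to the Minkowski length $\ell$ of $[x,y]$. Parametrized by proper time, they converge uniformly to $[x,y]$.

*Proof.* The straight segments are eventually timelike and their lengths tend to $\ell$. Maximizers exist by the Avez–Seifert theorem and stay in a bounded set. On that set, for any $\epsilon>0$ and large $j$, causal vectors satisfy
$$0\le-g_j(v,v)\le(1+\epsilon)(v^0)^2-(1-\epsilon)|\vec v|^2.$$
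The reverse triangle inequality for this constant metric shows that the maximal lengths tend to $\ell$.

Let $z$ be a limit of points of the maximizers at proper times $\lambda_j\to\lambda$. By the same inequality, $z-x$ and $y-z$ are future causal or zero, with Minkowski lengths at least $\lambda$ and $\ell-\lambda$. The equality case of the reverse triangle inequality gives $z=x+\lambda(y-x)/\ell$. ∎

### Proof of Theorem 2.1

It suffices to construct $\gamma$ for large $j$ along an arbitrary sequence $s_j\to0$. We work in $M_j$. Put $L=2/\eta$, $b=(L,0)$ and $a=(\eta/2,0)$.

*Step 1: choice of the geodesic.* By global hyperbolicity, $\exp_b$ maps the past timelike vectors before the cut locus diffeomorphically onto an open set $\Omega_j\subset I^-(b)$ of full measure (see [BEE, Ch. 9]). Let $\mathcal J(r,v)$ be its Jacobian at $rv$, where $v$ is a unit vector. The midpoint map
$$\Psi_j(\exp_b rv)=\exp_b(rv/2)$$
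is injective on $\Omega_j$. Its Jacobian with respect to $\mathrm{vol}_{g_j}$ is $2^{-d-1}\mathcal J(r/2,v)/\mathcal J(r,v)$.

Let $B$ be a small closed Euclidean ball about $a$. By Lemma 2.3, $\Psi_j(x)\to(x+b)/2$ uniformly on $B\cap\Omega_j$. Therefore
$$\limsup_j\mathrm{vol}_{g_j}\Psi_j(B\cap\Omega_j)\le2^{-d-1}|B|,\qquad \mathrm{vol}_{g_j}(B\cap\Omega_j)\to|B|.$$
So the mean of $\mathcal J(r/2,v)/\mathcal J(r,v)$ over $B\cap\Omega_j$ is at most $1+o(1)$.

Shrinking $B$ slowly with $j$, we obtain maximizers $\sigma_j(r)=\exp_b(rv_j)$, $0\le r\le r_j$, without conjugate points, such that
$$\sigma_j(r_j)\to a,\qquad \log\frac{\mathcal J(r_j/2,v_j)}{\mathcal J(r_j,v_j)}\le o(1).\tag{2.1}$$
By Lemma 2.3, $r_j\to L-\eta/2$ and $\sigma_j(r)\to(L-r,0)$ uniformly. Thus $\sigma_j$ eventually lies in the rescaled diamond $D(\eta s_j/4,2Ls_j)$. By (R), $\mathrm{Ric}(\sigma_j',\sigma_j')\ge-\epsilon_j$ with $0\le\epsilon_j\to0$.

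*Step 2: the Riccati equation.* Use a parallel orthonormal frame of $\sigma_j'^{\perp}$, and let $R_j$ be the symmetric matrix of $R(\cdot,\sigma_j')\sigma_j'$. Let $Y''+R_jY=0$, with $Y(0)=0$ and $Y'(0)=I$. Then $\mathcal J=r^{-d}\det Y$. The matrix $\beta_j=Y'Y^{-1}-I/r$ is symmetric, is $O(r)$ at $r=0$, and satisfies
$$(r^2\beta_j)'=-r^2(\beta_j^2+R_j),\qquad(\log\mathcal J)'=\operatorname{tr}\beta_j.\tag{2.2}$$
Hence the logarithm in (2.1) equals
$$\int_{r_j/2}^{r_j}r^{-2}\int_0^r u^2\big(|\beta_j|^2+\operatorname{tr}R_j\big)\,du\,dr.$$
Adding $\epsilon_j$ to the bracket makes it nonnegative and changes the integral by $o(1)$. Since $\lim r_j>L-\eta$, it follows that
$$\int_{1/\eta}^{L-\eta}\big(|\beta_j|^2+|\operatorname{tr}R_j|\big)\,dr\to0.\tag{2.3}$$

Set $\gamma(\lambda)=\sigma_j(L-\lambda)$ for $\eta\le\lambda\le1/\eta$. Uniform convergence to the axis gives (a), and (2.3) gives (b).

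For (c), write $R_j=-\beta_j'-2\beta_j/r-\beta_j^2$ and integrate the first term by parts. Since $\sup|\varphi|\le\eta^{-1/2}\|\varphi'\|_{L^2}$, (2.3) gives $|\int\varphi R_j|\le o(1)\|\varphi'\|_{L^2}$, uniformly in $\varphi$. Undoing the rescaling produces the stated powers of $s$. ∎

## 3. The Ricci criterion

To use Theorem 2.1, we must know that its geodesics cross many curvature scales.

**Definition.** A *clock* along $c$ consists of a $C^1$ future unit timelike field $n$ and a $C^1$ function $\rho>0$ on $D$, with $\rho(c(s))\to0$ as $s\to0$. We require a constant $A\ge1$ such that every future timelike vector $v$, with energy $E=-g(v,n)$, satisfies
$$A^{-1}E\le v(\rho)\le AE,\qquad g(\nabla_vn,v)\le AE^2/\rho.\tag{3.1}$$

For example, let $g=-N^2dt^2+h_t$, with unit normal $n$, second fundamental form $K$, and $t\to0$ along $c$. Then $(n,t)$ is a clock if $N$, $N^{-1}$, $t|K|_h$ and $t|\nabla^hN|_h$ are bounded.

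For any clock, $\rho$ increases along future timelike curves in $D$, and $\rho(c(s))\ge s/A$.

**Lemma 3.1.** Suppose $c$ has a clock. For each $Q>1$ there is $\Lambda>1$ such that $\rho(c(\Lambda s))\ge Q\rho(c(s))$ for all small $s$.

*Proof.* Along a future timelike geodesic $\sigma$ in $D$,
$$E'=-g(\nabla_{\sigma'}n,\sigma')\ge-A^2E\rho'/\rho.$$
Put $F=\rho^{A^2+1}$ and $G=(A^2+1)\rho^{A^2}E$. Then $G$ is nondecreasing and $G/A\le F'\le AG$.

Let $\mu=1/(8A^2)$ and $0<a<s^2$. Let $\sigma:[0,\ell]\to M'$ be a unit-speed maximizer from $c(a)$ to $c(s)$, so that $\ell\ge s-a$. Lemma 2.3 applies with $x=0$ and $y=(1,0)$, since the joining segments lie on the axis. It shows that $c(\mu s)\ll\sigma(2\mu s)$ for all small $s$, uniformly in $a$. Therefore
$$F(c(\mu s))\le F(c(a))+2\mu sA\,G(2\mu s),\qquad F(c(s))\ge\frac{s}{2A}\,G(2\mu s).$$
Combining these and letting $a\to0$ gives $F(c(\mu s))\le\frac12F(c(s))$. Now iterate. ∎

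**Theorem 3.2.** No past exit curve has a clock for which $\mathrm{Ric}(v,v)\ge\kappa E^2/\rho^2$ on $D$ for all timelike $v$, with a constant $\kappa>0$.

*Proof.* Such a bound implies (R). Take $\Lambda$ from Lemma 3.1 with $Q=e$, and take $\gamma$ from Theorem 2.1 with $\eta\le1/(2\Lambda)$. By (a), $\gamma(s/2)\ll c(s)$ and $c(\Lambda s)\ll\gamma(2\Lambda s)$. So $\log\rho$ increases by at least $1$ along $\gamma|_{[s/2,2\Lambda s]}$. By Cauchy–Schwarz and (b),
$$1\le2\Lambda s\int(\rho'/\rho)^2\,d\lambda\le\frac{2\Lambda A^2}{\kappa}\,s\int\mathrm{Ric}(\gamma',\gamma')\,d\lambda\le\frac{2\Lambda A^2}{\kappa}\,\eta.$$
This fails for small $\eta$. ∎

**Proof of Theorem B.** The pair $(\partial_t,t)$ is a clock along any past exit curve. Let $k$ be the spatial curvature. Since $a=t^{p+o(1)}$, we have $t^2k/a^2\to0$. For $v=E(\partial_t+w)$ with $|w|<1$,
$$
\begin{aligned}
\frac{t^2}{E^2}\mathrm{Ric}(v,v)&=t^2\Big[-d\,\frac{\ddot a}{a}+|w|^2\Big(\frac{\ddot a}{a}+(d-1)\frac{\dot a^2+k}{a^2}\Big)\Big]\\
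&=d\,p(1-p)(1-|w|^2)+(d-1)p|w|^2+o(1).
\end{aligned}
$$
This has a positive lower bound for small $t$, so Theorem 3.2 applies. ∎

**Corollary 3.3.** Let $g=-N^2dt^2+h_t$, $0<t<T$, have Cauchy slices, and suppose $N$, $N^{-1}$, $t|K|_h$ and $t|\nabla^hN|_h$ are bounded near $t=0$. Suppose there are a function $\phi$ and a constant $\kappa>0$ such that, uniformly as $t\to0$,
$$\mathrm{Ric}(v,v)\ge(v\phi)^2-o(t^{-2})\ \text{ for unit timelike }v,\qquad t\big(|n\phi|-|\nabla^h\phi|_h\big)\ge\kappa.$$
Then $g$ is past $C^0$-inextendible.

*Proof.* For future unit timelike $v$ we have $E\ge1$ and $|v\phi|\ge\kappa E/t$. So $\mathrm{Ric}(v,v)\ge\kappa^2E^2/(2t^2)$ for small $t$, and Theorem 3.2 applies. ∎

The corollary allows subleading potentials and additional matter obeying the strong energy condition. It requires no convergence and no upper curvature bound.

**Proof of Theorem A(1).** Here $\mathrm{Ric}=d\phi\otimes d\phi$. By [Sp], the maximal development is foliated by constant mean curvature Cauchy slices between a big bang and a big crunch. Let $t$ be the coordinate time from either end. The main theorem and sup-norm estimates of [Sp] give, uniformly as $t\to0$,
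$$N\to1,\qquad t|K|_h\le C,\qquad t|\nabla^hN|_h+t|\nabla^h\phi|_h\to0,$$
while $t|n\phi|$ stays close to its nonzero FLRW value. Apply Corollary 3.3 at both ends, and then (F1). ∎

## 4. The Kasner criterion

In vacuum we need the full tidal tensor.

A *model* is a spacetime $(0,\infty)\times G$, with $G$ a Lie group, carrying a metric $-dt^2+h_t$ and a left-invariant orthonormal frame with $e_0=\partial_t$. Its connection coefficients $\Gamma_\infty(t)$ and curvature components $\mathrm{Rm}_\infty(t)$ depend only on $t$.

Let $(n,\rho)$ be a clock along $c$, and let $r_j\to0$. A model is a *blow-up at the scales $r_j$* if $D$ has a $C^1$ orthonormal frame with $e_0=n$ in which
$$e_a\rho\to\delta^0_a,\qquad r_j\Gamma-\Gamma_\infty(\rho/r_j)\to0,\qquad r_j^2\mathrm{Rm}-\mathrm{Rm}_\infty(\rho/r_j)\to0,$$
uniformly on $D\cap\{r_j/Q\le\rho\le Qr_j\}$ for each $Q>1$. Only the limit is homogeneous.

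A causal geodesic with tangent $u$ is *tidal-free* if $\mathrm{Rm}(X,u,u,X)=0$ for all $X\perp u$ at every point. This says precisely that the generic condition fails along it.

We will use the following observation. If $u_j\to u$ are nonzero causal vectors and $X\perp u$, then
$$X_j=X-\frac{g(X,u_j)}{g(e_0,u_j)}\,e_0\quad\text{satisfies}\quad X_j\perp u_j,\quad X_j\to X.\tag{4.1}$$
In particular, the tidal-free condition passes to limits.

**Proposition 4.1.** If a past exit curve satisfies (R) and has a clock, then every blow-up contains a tidal-free causal geodesic defined for all $t\in(0,\infty)$.

*Proof.* Let $S$ be the inverse of $s\mapsto\rho(c(s))$, and put $s_j=S(r_j)$. Choose $\eta_j\to0$ so slowly that $s_j/\eta_j\to0$ and Theorem 2.1 supplies geodesics $\gamma_j$ for $(\eta_j,s_j)$.

Parametrize $\gamma_j$ by $x=\rho/r_j$. By (a) and Lemma 3.1, the ranges of $x$ exhaust $(0,\infty)$. By (a), the proper time satisfies
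$$\lambda_j(x)=(1+O(\eta_j))\,S(xr_j).\tag{4.2}$$

Let $E_j$ be the energy at $x=1$, and let $u_j$ be the frame components of $\gamma_j'/E_j$. Any parallel field $Y$ along $\gamma_j$ satisfies
$$\frac{dY^a}{dx}=-\Big((\Gamma_\infty)^a_{bc}(x)\,\frac{u_j^b}{u_j^0}+o(1)\Big)Y^c,\tag{4.3}$$
locally uniformly in $x$. The coefficients are locally bounded, however large $E_j$ is, because $|u_j^b|\le u_j^0$.

By Gronwall's inequality, $u_j^0$ is locally bounded above and away from zero. By Arzelà–Ascoli, a subsequence of $u_j$ converges locally uniformly to a causal solution $u$ of the limiting equation. This $u$ is the tangent of a causal geodesic of the model, with $t=x$ and $u^0(1)=1$. Moreover,
$$\frac{d\lambda_j}{dx}=\frac{r_j}{E_j}\Big(\frac1{u^0}+o(1)\Big).\tag{4.4}$$
By (4.2) and Lemma 3.1, $\lambda_j(2)\le Cs_j$. Integrating (4.4) over $[1,2]$ therefore gives $s_j^{-1}\le CE_j/r_j$.

Let $X\perp u$ be parallel in the model. By (4.1) at $x=1$ and (4.3), it is a locally uniform limit of parallel fields $X_j\perp\gamma_j'$. Apply (c) to $X_j$ and $\varphi=\psi(x)$, where $\psi\in C_c^1(0,\infty)$. The integral on the left of (c) equals
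$$\frac{E_j}{r_j}\Big(\int\psi\,\mathrm{Rm}_\infty(X,u,u,X)\frac{dx}{u^0}+o(1)\Big).$$
The right side of (c) is at most $C\eta_js_j^{-1/2}(E_j/r_j)^{1/2}\le C\eta_jE_j/r_j$. So the limiting integral vanishes for every $\psi$. ∎

The *Kasner model* with exponents $p=(p_1,\dots,p_d)$ is $-dt^2+\sum t^{2p_i}dx_i^2$, with frame $e_i=t^{-p_i}\partial_i$. Call $p$ *admissible* if all $p_i<1$ and at least two $p_i$ are nonzero. If $\sum p_i=1$ and $\sum p_i^2\le1$, as in vacuum or with a scalar field, only the flat exponents $(1,0,\dots,0)$ and their permutations are inadmissible.

**Lemma 4.2.** Suppose an admissible Kasner model contains a tidal-free causal geodesic defined for all $t>0$. Then, after reordering, $p_1<0$ and $p_i\in\{0,1+p_1\}$ for $i\ge2$. Moreover, the tangent of the geodesic is a constant multiple of $t^{-p_1}(e_0\pm e_1)$.

*Proof.* Regard $p$ as a diagonal matrix. The tangent is $E(e_0+w)$, where
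$$Ew=P=t^{-p}P_0,\qquad E^2=\mathsf m^2+|P|^2,$$
with constants $P_0$ and $\mathsf m\ge0$. For spatial $X$ and $U=e_0+w$,
$$t^2\mathrm{Rm}(X,U,U,X)=\langle(p-p^2)X,X\rangle+\langle pX,X\rangle\langle pw,w\rangle-\langle pX,w\rangle^2.\tag{4.5}$$
If $P_0=0$, then every $p_i(1-p_i)$ vanishes, contradicting admissibility.

So let $q$ be the largest exponent in whose eigenspace $P_0$ has a nonzero component. As $t\to0$, we have $w\to\sqrt\omega\,e$, where $e$ is a unit $q$-eigenvector and $\omega\in[0,1]$. Passing to the limit in (4.5), every eigenvalue $q'$ of $p$ on $e^\perp$ satisfies
$$q'(1-q'+q\omega)=0.$$
Some $q'$ is nonzero, so $q\omega=q'-1<0$. Thus $q<0$ and $\omega>0$.

Since $q<0$, we have $P\to0$, and $\omega>0$ then forces $\mathsf m=0$ and $\omega=1$. Every $q'$ is therefore $0$ or $1+q$. Hence $q$ is the smallest exponent and is simple. By the choice of $q$, $P_0$ is parallel to $e$. ∎

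Say that $M$ is *asymptotically Kasner along $c$* if there is a clock for which one fixed Kasner model is a blow-up at every sequence of scales.

**Theorem 4.3.** There is no past exit curve that satisfies (R) and along which $M$ is asymptotically Kasner with admissible exponents.

*Proof.* Suppose there is one. Take any $r_j\to0$ and pass to a subsequence as in Proposition 4.1. By Lemma 4.2, $q=\min p_i<0$ and $u^0=x^{-q}$.

Put $\kappa=\int_1^2x^q\,dx<1$, and choose $\delta>0$ with $\int_\delta^1x^q\,dx>1$. By (4.4), for large $j$,
$$\lambda_j(2)-\lambda_j(1)=(\kappa+o(1))\frac{r_j}{E_j},\qquad\lambda_j(1)\ge\lambda_j(1)-\lambda_j(\delta)\ge\frac{r_j}{E_j}.$$
Since the sequence was arbitrary, (4.2) gives
$$\limsup_{r\to0}\frac{S(2r)}{S(r)}\le1+\kappa<2.$$
Hence $S(r)/r\to\infty$ along a dyadic sequence. But $\rho(c(s))\ge s/A$ says that $S(r)\le Ar$, a contradiction. ∎

Two nonzero exponents are necessary. For exponents $(p,0,\dots,0)$ with $0<p<1$, the timelike convergence condition holds. In the coordinates given by $du=t^pdt$ and $dv=t^{-p}dt+dx_1$, the metric is $-2\,du\,dv+t^{2p}dv^2+\sum_{i\ge2}dx_i^2$. This extends continuously across $u=0$, as in [GL].

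## 5. Proof of Theorem A(2) and A(3)

In both cases $g=-N^2dt^2+h_t$ on $(0,T]\times\mathbb T^d$, and $\mathrm{Ric}=d\phi\otimes d\phi$, with $\phi$ constant in vacuum. Let $e_I=e_I^i\partial_i$ be a spatial orthonormal frame with spatial connection coefficients $\gamma_{IJL}$. We use the following estimates, uniform as $t\to0$, for some $q<1$:
$$
\begin{gathered}
N\to1,\qquad t\,g(\nabla_{e_0}e_I,e_J)\to0,\qquad tK_{IJ}\to\mathcal K_{IJ}(x)\ \text{ in }C^1(\mathbb T^d),\\
|e_I^i|+|e_IN|+|e_I\phi|+|\gamma_{IJL}|+|\partial_x\gamma_{IJL}|\le Ct^{-q}.
\end{gathered}\tag{5.1}
$$
Here $\operatorname{tr}\mathcal K=1$ and all eigenvalues of $\mathcal K$ are less than $1$, so they are admissible.

**The estimates imply inextendibility.** Let $c$ be a past exit curve. Causal curves have coordinate speed $O(t^{-q})$, which is integrable. So $c$ has a spatial limit $x_0$, and the slices of $I^+(c)$ shrink to $x_0$ as $t\to0$. Rotate the frame by a constant matrix so that $\mathcal K(x_0)=\mathrm{diag}(p)$.

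The pair $(e_0,t)$ is a clock, and $t\Gamma$ converges on $I^+(c)$ to its Kasner value. The curvature components behave as follows.

- The intrinsic curvature of the slices is $O(t^{-2q})$. By the Gauss equation, the spatial components of $t^2\mathrm{Rm}$ converge to their Kasner values.
- By the Codazzi equation, the components of $\mathrm{Rm}$ with one normal index are $O(t^{-1-q})$.
- The components with two normal indices are determined by the spatial components and by $\mathrm{Ric}_{IJ}=O(t^{-2q})$. The Kasner model has $\mathrm{Ric}_{IJ}=0$ because $\sum p_i=1$. So these components also have the Kasner limit.

Thus $M$ is asymptotically Kasner along $c$, contradicting Theorem 4.3.

**The solutions of [FRS].** Their frame is Fermi–Walker transported, so $g(\nabla_{e_0}e_I,e_J)=0$. The remaining bounds in (5.1) are among the low-order estimates and limits in the main theorems of [FRS, §6]. The final exponents sum to $1$ and are close to the background exponents, which are less than $1$. This proves A(2).

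**The solutions of [FL].** Here $N=1$ and $h=\sum a_{ij}t^{2p_{\max(i,j)}}dx^idx^j$, with smooth vacuum Kasner exponents $p_1(x)<p_2(x)<p_3(x)<1$. With $k=-K$, these solutions satisfy, for $|\alpha|\le2$ and some $\epsilon>0$,
$$\partial_x^\alpha(a_{ij}-c_{ij})=O(t^\epsilon),\qquad\partial_x^\alpha(tk_i{}^j+p_i\delta_i^j)=O(t^{\epsilon+2p_i-2p_j})\quad(i\ge j).$$
The $c_{ij}(x)$ are smooth, with $c_{ii}>0$. See [FL, Theorem 1.1] and the estimates recorded with the uniqueness theorem there.

Completing squares, starting with $dx^3$, gives an orthonormal coframe and its dual frame
$$\vartheta^I=t^{p_I}\sum_{i\le I}b_{Ii}\,dx^i,\qquad e_I=t^{-p_I}\sum_{i\ge I}(b^{-1})_{iI}\,\partial_i,$$
with $b$ and $b^{-1}$ bounded in $C^2(\mathbb T^3)$.

For $I<J$, the function $\vartheta^L([e_I,e_J])$ vanishes unless $L\ge I$. In that case it and its first spatial derivatives are $O(t^{p_L-p_I-p_J}\log^2t)$. This gives the second line of (5.1) for any $q\in(\max p_3,1)$.

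For $I\ge J$, the sum $k_{IJ}=k_i{}^je_I^i\vartheta^J_j$ involves only indices $i\ge I\ge J\ge j$. So $tK_{IJ}\to p_I\delta_{IJ}$ in $C^1$, and by symmetry this holds for all $I,J$.

Finally, the matrix $\vartheta^J([\partial_t,e_I])$ is triangular with symmetric part $-K_{IJ}$. Its antisymmetric part, which is $g(\nabla_{e_0}e_I,e_J)$, is therefore $o(1/t)$. This proves (5.1) and A(3). ∎

## 6. Proof of Theorem C

A vacuum $T^3$-Gowdy metric on $(0,\infty)\times T^3$ has the form
$$g=N^2(-dt^2+d\theta^2)+t\big(e^P(d\sigma+Q\,d\delta)^2+e^{-P}d\delta^2\big).$$
The map $\Phi=(P,Q)$ depends on $(t,\theta)$ and takes values in the hyperbolic plane with metric $dP^2+e^{2P}dQ^2$. The equations are
$$\nabla_t\Phi_t+\frac{\Phi_t}t=\nabla_\theta\Phi_\theta,\qquad \frac{tN_t}N=\frac{|t\Phi_t|^2+|t\Phi_\theta|^2-1}{4},\qquad \frac{tN_\theta}N=\frac{\langle t\Phi_t,t\Phi_\theta\rangle}2.$$

We quote three results of Ringström.

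- The spacetime is future causally geodesically complete [R3].
- For each $\theta_0$ there is $v\in\mathbb R$ such that
$$Y:=(tP_t,\ te^PQ_t,\ tP_\theta,\ te^PQ_\theta)\to(-v,0,0,0)$$
as $t\to0$, uniformly in the cone $\mathcal C=\{|\theta-\theta_0|\le t\}$ [R4]. The number $|v|$ is the asymptotic velocity at $\theta_0$.
- For an open and dense set of smooth data, the asymptotic velocity is nowhere $1$ [R4, R5].

By (F1) and (F2), it suffices to exclude a past exit curve $c$. Along $c$, $\theta$ converges to some $\theta_0$, and $I^+(c)$ lies in the corresponding cone $\mathcal C$. All limits below are uniform in $\mathcal C$.

*Step 1: the derivatives of $Y$.* Put $A_\pm=t(\Phi_t\pm\Phi_\theta)$. The wave map equation reads
$$(\nabla_t\mp\nabla_\theta)A_\pm=\frac{A_\pm-A_\mp}{2t}.$$
Commuting with $\nabla_\theta$ produces a curvature term of size at most $C|\Phi_t||\Phi_\theta||A_\pm|=o(t^{-2})$. Hence $B_\pm=t^{-1/2}\nabla_\theta A_\pm$ satisfies
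$$(\nabla_t\mp\nabla_\theta)B_\pm=-\frac{B_\mp}{2t}+o(t^{-5/2}).$$

Let $b(t)$ be the maximum of $|B_+|$ and $|B_-|$ on the $t$-slice of $\mathcal C$. Characteristics followed towards larger $t$ stay in $\mathcal C$, so
$$b(t)\le f(t):=b(t_0)+\int_t^{t_0}\Big(\frac{b(u)}{2u}+o(u^{-5/2})\Big)du.$$
Then $-(t^{1/2}f)'\le o(t^{-2})$, and so $t^{1/2}b=o(1/t)$. Thus $t\nabla_\theta(t\Phi_t)$ and $t\nabla_\theta(t\Phi_\theta)$ tend to zero. The same follows for
$$t\nabla_t(t\Phi_t)=t\nabla_\theta(t\Phi_\theta),\qquad t\nabla_t(t\Phi_\theta)=t\Phi_\theta+t\nabla_\theta(t\Phi_t).$$

The vector $Y$ lists the components of $t\Phi_t$ and $t\Phi_\theta$ in the orthonormal frame $(\partial_P,e^{-P}\partial_Q)$. The connection form of this frame is $\pm e^PdQ$, which tends to zero on $t\Phi_t$ and $t\Phi_\theta$. Hence $t\partial_tY\to0$ and $t\partial_\theta Y\to0$.

*Step 2: the blow-up.* Use the orthonormal frame
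$$N^{-1}\partial_t,\qquad N^{-1}\partial_\theta,\qquad t^{-1/2}e^{-P/2}\partial_\sigma,\qquad t^{-1/2}e^{P/2}(\partial_\delta-Q\partial_\sigma).$$
Its structure functions, multiplied by $tN$, are polynomials in $Y$. So $tN\Gamma$ is a polynomial in $Y$, and $(tN)^2\mathrm{Rm}$ is a polynomial in $Y$, $t\partial_tY$ and $t\partial_\theta Y$. Both converge to their values for the exact solution $P=-v\log t$, $Q=0$. That solution is Kasner with exponents
$$p=\frac{(v^2-1,\ 2-2v,\ 2+2v)}{v^2+3},$$
which are admissible when $|v|\ne1$.

Put $\rho=4tN/(v^2+3)$. The equations for $N$ give $e_a\rho\to\delta_a^0$. They also give $d\log\rho/d\log t\to(v^2+3)/4$ along $c$, so $\rho\to0$ there. Thus $(e_0,\rho)$ is a clock.

Since $\rho$ is bounded below on compact time slabs, $\rho\to0$ in $D$ forces $t\to0$. So $M$ is asymptotically Kasner along $c$, contradicting Theorem 4.3. ∎

## 7. Proof of Theorem D

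We use the conventions and arXiv numbering of [R1]. By its Lemma 2, after a choice of time orientation, a development not of type IX is either complete, or is future complete with mean curvature $\theta>0$. A type IX development has $\theta>0$ near its past end and $\theta<0$ near its future end.

By (F1), (F2) and time reversal, it suffices to exclude a past exit curve for a non-LRS solution with $\theta>0$ near its past end. Suppose that one exists.

There is an invariant orthonormal frame with $K=\mathrm{diag}(H_i)$ and $[e_2,e_3]=n_1e_1$, and cyclically. The Wainwright–Hsu variables $z=(N_1,N_2,N_3,\Sigma_+,\Sigma_-)$ are
$$N_i=\frac{n_i}\theta,\qquad\Sigma_+=\frac12-\frac{3H_1}{2\theta},\qquad\Sigma_-=\frac{\sqrt3\,(H_2-H_3)}{2\theta}.$$
In the time $\tau$ given by $dt/d\tau=3/\theta$, they solve a polynomial autonomous system, and the past end is $\tau\to-\infty$. With $q=2(\Sigma_+^2+\Sigma_-^2)$, the equations we need are
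$$
\begin{gathered}
N_1'=(q-4\Sigma_+)N_1,\qquad N_{2,3}'=(q+2\Sigma_+\pm2\sqrt3\,\Sigma_-)N_{2,3},\qquad\theta'=-(1+q)\theta,\\
\Sigma_-'=-(2-q)\Sigma_--\tfrac{3\sqrt3}2(N_3-N_2)(N_1-N_2-N_3),\\
\Sigma_+^2+\Sigma_-^2+\tfrac34\Big(\sum_i N_i^2-2\sum_{i<j}N_iN_j\Big)=1.
\end{gathered}
$$

The points with $N_1=N_2=N_3=0$ form the Kasner circle. The values of $(\Sigma_+,\Sigma_-)$ at its three flat points are called *special*. Let $\alpha$ be the set of limit points of $z$ as $\tau\to-\infty$. For a non-LRS solution, the following facts are known.

- **(B1)** $(\Sigma_+,\Sigma_-)$ does not converge to a special value [R1, Proposition 1].
- **(B2)** In types I, II, VI$_0$ and VII$_0$, $z$ converges to a Kasner point (Rendall; see [R1, Theorem 2]).
- **(B3)** In types VIII and IX, if $\alpha$ contains a point with non-special $(\Sigma_+,\Sigma_-)$, then it contains a non-flat Kasner point [R1, Lemma 14].
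- **(B4)** In type IX, $N_iN_j\to0$ for $i\ne j$ [R2].

**Lemma 7.1.** The solution $z(\tau)$ is bounded for $\tau\le0$.

*Proof.* By (B2), (B4) and the constraint, only type VIII remains. Take $N_1<0<N_2,N_3$ and put
$$
\begin{gathered}
\nu=-N_1,\qquad B=N_2+N_3,\qquad m=\sqrt{N_2N_3},\qquad\Delta=\nu m^2,\\
u=1+\Sigma_+,\qquad x=\Sigma_-,\qquad y=\tfrac{\sqrt3}2(N_2-N_3),\qquad\kappa=\tfrac34\nu^2+\tfrac32\nu B.
\end{gathered}
$$
The constraint reads $x^2+y^2+\kappa=2u-u^2$. It bounds $u,x,y,\nu$ and gives $x^2+y^2+\kappa\le2u$. It remains to bound $m$.

With $h=q+2\Sigma_+=u^2+x^2-y^2-\kappa$, the equations give
$$m'=hm,\qquad y'=hy+3Bx,\qquad x'=-2(y^2+\kappa)x-3(B+\nu)y,\qquad\Delta'=3q\Delta.$$
Suppose $m\ge1$. Then $0\le B-2m\le y^2/3$, and therefore
$$(xy)'=6m(x^2-y^2)+O(u^2+\nu).$$
Also $\nu+m\kappa=O(\Delta)$. Hence, for an absolute constant $C$,
$$(m-xy/6)'\ge(m-C)u^2-C\Delta.$$

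Moreover $\Delta'\ge6(1-u)^2\Delta\ge(3-6u^2)\Delta$, and $\Delta\le\Delta(0)$ for $\tau\le0$. It follows that
$$V=m-xy/6+C\Delta$$
is nondecreasing wherever $\tau\le0$ and $m\ge m_0:=1+C+6C\Delta(0)$.

The difference $V-m$ is bounded for $\tau\le0$. If $m(\tau)>m_0$, compare $V(\tau)$ with its value at the first later time at which $m=m_0$, or at time $0$ if that comes first. This bounds $m$. ∎

**Step 1: limit points give blow-ups.** We have $d(\theta^{-1})/dt=(1+q)/3$, and $\theta\to\infty$ at the past end. By Lemma 7.1, we may place that end at $t=0$, and then $C^{-1}\le t\theta\le3$. The components of $\Gamma/\theta$ and $\mathrm{Rm}/\theta^2$ are polynomials in $z$. In particular, $(\partial_t,t)$ is a clock.

Let $z(\tau_j)\to z_*\in\alpha$ with $\tau_j\to-\infty$. Put $r_j=t(\tau_j)$, and pass to a subsequence along which $r_j\theta(r_j)$ converges. By continuous dependence for ODEs, the vacuum solution through $z_*$ is a blow-up at the scales $r_j$. It is defined for all $t>0$ and obeys the same bounds on $t\theta$. Its orbit therefore exists for all $\tau\in\mathbb R$, and it lies in the compact set $\alpha$. Proposition 4.1 gives:

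$(*)$ *For every $z_*\in\alpha$, the spacetime through $z_*$ contains a tidal-free causal geodesic defined for all $t>0$.*

In the types covered by (B2), $z$ converges to a Kasner point, which is non-flat by (B1). Theorem 4.3 then gives a contradiction. So assume the type is VIII or IX.

**Step 2: reduction to one Kasner point.** The set $\alpha$ is compact and connected. By (B1) and (B3), it contains a non-flat Kasner point. By $(*)$ and Lemma 4.2, every non-flat Kasner point in $\alpha$ has exponents $(-\frac13,\frac23,\frac23)$ up to order. After relabelling, $\alpha$ contains the Kasner point $z_Q$ with $(\Sigma_+,\Sigma_-)=(1,0)$.

Choose a closed ball $U$ about $z_Q$ that contains no other Kasner point of $\alpha$, and in which
$$N_1'/N_1\le-1,\qquad N_2'/N_2\ge1,\qquad N_3'/N_3\ge1.$$
Since $N_1\ne0$, the solution is outside $U$ at arbitrarily negative times.

Take $\tau_j\to-\infty$ with $z(\tau_j)\to z_Q$. Let $\tau_j'$ be the first later time at which $z\in\partial U$. Then $\tau_j'\to-\infty$. Also $\tau_j'-\tau_j\to\infty$, because $z_Q$ is a fixed point.

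A limit $z_*$ of $z(\tau_j')$ lies in $\alpha\cap\partial U$, and its orbit stays in $U$ for $\tau\le0$. On this orbit, $N_1=0$, and $N_2,N_3\to0$ as $\tau\to-\infty$. Its past limit points are thus Kasner points in $\alpha\cap U$. So the orbit converges to $z_Q$ as $\tau\to-\infty$.

**Step 3: the spacetime through $z_*$ violates $(*)$.** In this spacetime,
$$t(H_1,H_2,H_3)\to(-\tfrac13,\tfrac23,\tfrac23)\quad\text{as }t\to0.$$
Let $\gamma$ be the geodesic given by $(*)$, with $\gamma'=E(e_0+w)$. Rescale at any sequence of times tending to $0$. By (4.3) and (4.1), a subsequence of the rescaled tangents converges to that of a tidal-free geodesic of the Kasner model $z_Q$. Lemma 4.2 then gives $w\to\pm e_1$. Hence
$$\frac{d\log E}{d\log t}=-tK(w,w)\to\frac13.$$
So $E\to0$ as $t\to0$, and $\gamma$ is null.

Since $n_1=0$, the fields $e_2,e_3$ span an abelian ideal. On the universal cover the metric is therefore
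$$-dt^2+a_1^2dx^2+a_2^2(\omega^2)^2+a_3^2(\omega^3)^2,\qquad\omega^A=(e^{xL})^A{}_B\,dy^B,$$
where $L$ is a constant $2\times2$ matrix and $\dot a_i/a_i=H_i$.

As $t\to0$, the coordinate $x$ stays bounded along $\gamma$, while $a_2,a_3\to0$. So the norms of the Killing fields $\xi_A=\partial/\partial y^A$ tend to zero along $\gamma$. The conserved quantities $g(\xi_A,\gamma')$ are bounded by $E|\xi_A|$, so they vanish. Thus $\gamma'=E(e_0\pm e_1)$.

The $\xi_A$ are Jacobi fields orthogonal to $\gamma'$. Since $\gamma$ is tidal-free, their components in a parallel frame of $\gamma'^\perp/\gamma'$ are affine functions of the affine parameter $\lambda$. They are nonzero and tend to zero at the past end. So that end has finite affine parameter, say $\lambda=0$, and $g(\xi_A,\xi_B)$ is $\lambda^2$ times a constant matrix.

The field $e_0\pm e_1$ commutes with the $\xi_A$. It follows that $\mathcal L_{e_0\pm e_1}g$ is a multiple of $g$ on $\mathrm{span}(e_2,e_3)$. Its diagonal entries there are $2H_2$ and $2H_3$, and its off-diagonal entry is $\pm(n_2-n_3)$. Hence $\Sigma_-=0$ and $N_2=N_3$ on the whole orbit.

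The constraint and the limit $z_Q$ now give $\Sigma_+=1$, so $N_2'=4N_2$. The orbit is bounded for all $\tau\in\mathbb R$, so $N_2=N_3=0$. Thus $z_*=z_Q$, contradicting $z_*\in\partial U$. ∎

The argument uses only the invariant frame of $M$, so Theorem D also holds on every quotient by a discrete group of left translations.
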